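\documentclass[reqno,12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathsf M}

\begin{document}

\title[Boltzmann--Grad limit for polyatomic gases]{Long-time derivation of the Boltzmann equation for polyatomic gases via insertion of one molecule}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We derive the Boltzmann equation from the deterministic dynamics of molecules which may be non-spherical, may rotate and vibrate, and may interact through many-body forces of finite range. The derivation holds for measurable positive data of any size, on every time interval on which the solution is bounded by a Maxwellian. The proof uses no cluster expansion. It rests on a recursion for the likelihood ratio of inserting one molecule, combined with a barrier from the gain-only equation.
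\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main results}

\subsection{Background.}
Boltzmann's equation raises two basic questions: whether it has good solutions, and whether these solutions describe a gas of Newtonian molecules. Chen, Denlinger and Pavlovi\'c \cite{CDP} treat the first question for the constant kernel in the plane. They solve the gain-only equation and use its solution as a barrier in the Kaniel--Shinbrot iteration \cite{KS}. Their tools came from a study of the Boltzmann hierarchy \cite{CDP2}, which belongs to the second question. That question is the subject of this paper.

Lanford \cite{La} derived the equation from hard spheres for a short time. Short-time results are also known for radial potentials \cite{GST,PSS}, mixtures \cite{AMP} and singular data \cite{Qi}, and there is a global result near vacuum \cite{IP}. Deng, Hani and Ma \cite{DHM,DHM2} removed the restriction on time: their derivation holds as long as the solution has a Gaussian bound. See \cite{Hua} for higher-dimensional tori. Long-time derivations have since been obtained for short-range potentials \cite{DJW}, and for all stable radial potentials of finite range \cite{OAI}.

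These results concern particles without internal structure. Most real gases consist of molecules which are not spherical and which exchange energy with their rotations and vibrations. The corresponding Boltzmann equation is classical \cite{CC,Ta,CL}, but to our knowledge it has not been derived from the dynamics, even for a short time. Its scattering law is not explicit, and the internal phases oscillate on the time scale of one collision. Moreover, the geometry of repeated collisions, which is central to \cite{DHM}, is hard to control.

\subsection{Summary of the present work.}
We derive the polyatomic equation on the whole lifespan of its solution, without counting recollisions.

Consider the ratio $\lambda(\ell)$ between the probability densities of the gas with and without an extra molecule on a free trajectory $\ell$. Run backward, the extra molecule meets a molecule of the gas on some trajectory $\ell_*$. Removing that molecule and undoing the collision gives
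\begin{equation}\label{eq:rec}
\lambda(\ell)=\frac{\lambda(\ell')\,\lambda(\ell_*')}{\lambda(\ell_*)},
\end{equation}
where $\ell',\ell_*'$ are the incoming trajectories. Molecules occupy $\ell_*$ with density $\lambda(\ell_*)$. On average the denominator therefore cancels, and the gain term appears.

Call a molecule \emph{good} if this recursion terminates. We know nothing about the other molecules, and they might be aimed at the good ones. The main point is that aiming is impossible: after an average over the parameters of the last collision, a good molecule has bounded density given all the others. This gives a linear inequality for the fraction of molecules that are not good, and forces it to vanish. As in \cite{CDP}, the upper bounds come first, from the gain term alone. The loss term is restored afterwards by a uniqueness argument.

The ratio $\lambda$ is the Papangelou intensity, and \eqref{eq:gnz} below is the Georgii--Nguyen--Zessin identity \cite{Ge,NZ}. Recursions like \eqref{eq:rec} are familiar from the cavity method \cite{MPV} and from Weitz's tree expansion \cite{We}. Restarting the argument on short time layers is taken from \cite{DHM}. The balance laws in Section \ref{sec:good} resemble the Hamiltonian system of \cite{BGSS}.

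\subsection{The molecular model.}
Let $d\ge2$. A molecule has a position $x\in\mathbb T^d$, a velocity $v\in\mathbb R^d$, and an internal state $\zeta$ in a standard $\sigma$-finite measure space $(\mathcal M,d\zeta)$. On $\mathcal M$ we are given a measurable, measure-preserving flow $\phi_t$ and an invariant energy $e\geq0$, with $\int e^{-be(\zeta)}d\zeta<\infty$ for all $b>0$. We write
\[
\xi=(v,\zeta),\qquad z=(x,\xi),\qquad E(\xi)=\tfrac12|v|^2+e(\zeta).
\]
The range of the interaction is $\eps$. A \emph{line} is a free trajectory
\[
\ell(t)=(x+tv,\ v,\ \phi_{t/\eps}\zeta).
\]
The measure $dz$, taken at any time, defines a measure $d\ell$ on lines. Two groups of molecules, or two subsets of spacetime, are \emph{apart} if their distance exceeds $\eps$ at each time under consideration. We assume the following.

\begin{itemize}
\item[(H1)] For each $N$ there is a flow, defined almost everywhere on the admissible configurations, which preserves $dz_1\cdots dz_N$ and commutes with permutations. Positions are Lipschitz, with $\dot x_i=v_i$. A single molecule moves on a line. The union of two groups which are apart is a solution if and only if each group is.
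\item[(H2)] There is a conserved energy $\mathcal E\ge\frac12\sum|v_i|^2-C_0N$. It is additive over groups which are apart, and equals $E$ for one molecule.
\item[(H3)] An encounter of two molecules is the rescaling, by $\eps$ in $t$ and $x$, of a fixed dynamics on $\mathbb R^d$ which is invariant under translations and Galilean boosts. Almost every encounter has finite duration, in both directions of time.
\end{itemize}

For two molecules in the states $(x,\xi)$ and $(x-\eps\omega,\xi_*)$, with $\omega\in\mathbb S^{d-1}$, put $B_\pm=((v-v_*)\cdot\omega)_\pm$. If $B_+>0$, they are leaving an encounter. They entered it a time $\eps\tau\ge0$ earlier, with data $(\xi',\xi_*',\omega')$. The scattering map $(\xi,\xi_*,\omega)\mapsto(\xi',\xi'_*,\omega')$ conserves $E+E_*$. By Liouville's theorem it carries the outgoing flux $B_+d\omega\, d\xi\, d\xi_*$ to the incoming flux. Our last assumption says that molecules are not scattered into preferred velocities.

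\begin{itemize}
\item[(H4)] For almost every $(v,\xi_*)$, neither $v'$ nor $v_*'$ has an atom under the measure $B_+\,d\omega\,d\zeta$. The same holds for the inverse of the scattering map.
\end{itemize}

Boltzmann's equation for this gas is
\begin{equation}\label{eq:B}
(\partial_t+v\cdot\nabla_x)f=\Big\langle\int B_+\big(f(\xi')f(\xi_*')-f(\xi)f(\xi_*)\big)\,d\omega\,d\xi_*\Big\rangle ,
\end{equation}
where $\langle\cdot\rangle$ is the Birkhoff average in $\zeta$ along $\phi$. A \emph{mild solution} is a function which is invariant under $\phi$ and satisfies the time-integrated form of \eqref{eq:B} along almost every line.

\subsection{Main results.}
Put $\mu=\eps^{1-d}$. The initial configuration has the grand canonical law
\[
\frac1{\mathcal Z}\sum_N\frac{\mu^N}{N!}\,W_0\,dz_1\cdots dz_N,\qquad
W_0=\prod_i f_0(z_i)\prod_{i<j}\mathbf 1_{|x_i-x_j|>\eps}.
\]
The correlation functions are defined by
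\[
\int\varphi\, f_k^\eps(t)=\mu^{-k}\,\E\sum_{j_1,\dots,j_k\text{ distinct}}\varphi\big(z_{j_1}(t),\dots,z_{j_k}(t)\big).
\]

\begin{theorem}\label{thm:main}
Assume (H1)--(H4). Let $T,A,\beta>0$ be arbitrary. Suppose $f$ is a mild solution of \eqref{eq:B} on $[0,T]$ such that
\[
0\le f\le Ae^{-\beta E},\qquad f_0=f(0)>0\ \text{ almost everywhere}.
\]
Then for every $k\geq1$,
\[
\lim_{\eps\to0}\ \sup_{0\le t\le T}\big\|f_k^\eps(t)-f(t)^{\otimes k}\big\|_{L^1}=0 .
\]
\end{theorem}

\begin{remark}
Section \ref{sec:ex} verifies (H1)--(H4) for a class of Hamiltonian molecules of arbitrary anisotropy, and for rough spheres. Nothing beyond (H1) and (H2) is assumed about the motion of three or more molecules in contact. No continuity of $f_0$ is assumed.
\end{remark}

\begin{remark}
For hard spheres and radial potentials with differentiable data, conclusions of this type are known from the works cited above. Our proof is independent of them, but it gives no rate and it needs $f_0>0$. Hypothesis (H4) requires almost every encounter within distance $\eps$ to cause a deflection, so it excludes hard non-spherical bodies with no surrounding force. We make no claim about global regularity for \eqref{eq:B}.
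\end{remark}

\section{Example: non-spherical molecules}\label{sec:ex}

In this section we check the hypotheses for concrete gases.

Let $\mathcal M$ be a connected real-analytic symplectic manifold with its Liouville measure. Let $e$ be analytic and proper, with the integrability required above, and let $\phi$ be its Hamiltonian flow. Examples are $T^*\mathbb S^2$ for diatomic molecules, $T^*SO(3)$ for rigid bodies, and their products with oscillators. Consider the pair potential
\[
U(r,\zeta,\zeta_*)=(|r|^{-2}-1)_+^3\ a(r/|r|,\zeta,\zeta_*),\qquad r=(x-x_*)/\eps .
\]
Here $a$ is any analytic function which is bounded below by a positive constant and symmetric under exchange of the molecules.

We may add non-negative symmetric $C^2$ potentials of $k\ge3$ molecules, depending on positions and internal states. Each should vanish unless its $k$ centres are connected by steps of length at most $\eps$. With $\mathcal E$ the total energy, the equations of motion are
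\[
\dot x_i=v_i,\qquad \dot v_i=-\nabla_{x_i}\mathcal E,\qquad \dot\zeta_i=\eps^{-1}X_i,
\]
where $X_i$ is the Hamiltonian vector field of $\mathcal E$ in $\zeta_i$.

\begin{proposition}
This gas satisfies (H1)--(H4).
\end{proposition}

\begin{proof}
The sublevel sets of $\mathcal E$ are compact and avoid the singularities of $U$. This gives (H1) and (H2).

In a rescaled encounter with relative velocity $w$,
\[
\frac{d^2}{dt^2}\frac{|r|^2}2=|w|^2-2r\cdot\nabla_rU\ge|w|^2+c(1-|r|)^2 .
\]
So every pair which enters the unit ball transversally leaves it transversally in finite time. This gives (H3), and shows that the outgoing $w$ is an analytic function of the incoming data.

Fix the incoming $w\neq0$ and $\zeta_*$. The remaining incoming data $(\omega,\zeta)$ form a connected set. As $\omega\cdot w\to0$ the duration tends to zero, and during the encounter
\[
-\nabla_rU=(|r|^{-2}-1)^2\big(6a\,\omega+o(1)\big).
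\]
The total impulse is therefore non-zero and tends to zero. Thus the outgoing $w$ is a non-constant analytic function of $(\omega,\zeta)$, and its level sets are null. Conservation of momentum gives (H4). The argument is the same backward in time.
\end{proof}

For the rough spheres of Bryan and Pidduck \cite[Ch.~11]{CC}, $\zeta\in\mathbb R^3$ is the spin and $\phi$ is trivial. A collision reverses the relative velocity of the two points in contact. It is a linear, energy-preserving involution which reverses $(v-v_*)\cdot\omega$, so the flow is constructed as for hard spheres \cite{Al}. The tangential impulse is a non-constant affine function of $\zeta$, which gives (H4). Ordinary hard spheres are the case where $\mathcal M$ is a point.

\section{Technical preliminary: inserting one molecule}

In this section we make \eqref{eq:rec} precise. Configurations are unlabelled. Every configuration that we evolve has an absolutely continuous law, so we ignore null sets, and we take $f_0$ positive everywhere. Constants $C$ depend only on the model and on $A,\beta,T$, unless a subscript says otherwise. The symbol $o(1)$ refers to $\eps\to0$ with the other parameters fixed.

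\subsection{Local modifications.}
Let $D$ be a subset of spacetime. A solution $\tilde H$ is a \emph{$D$-modification} of a solution $H$ if, at each time, we can write
\[
H=S\cup R,\qquad \tilde H=S\cup\tilde R,
\]
where $R$ and $\tilde R$ lie in $D$ and are apart from $S$. This relation is symmetric. By intersecting the common parts, one sees that a $D_2$-modification of a $D_1$-modification is a $(D_1\cup D_2)$-modification.

\begin{lemma}\label{lem:sup}
Let $H_i$ be a $D_i$-modification of $H$ for $i=1,2$, with $D_1,D_2$ apart. Then $H_1+H_2-H$ is a solution, and it is a $D_2$-modification of $H_1$.
\end{lemma}

\begin{proof}
At a given time we have $H=S\cup R_1\cup R_2$, $H_1=S\cup\tilde R_1\cup R_2$ and $H_2=S\cup R_1\cup\tilde R_2$. The groups $S$, $R_1\cup\tilde R_1$ and $R_2\cup\tilde R_2$ are pairwise apart, and remain so at nearby times. By (H1), $S\cup\tilde R_1\cup\tilde R_2$ is a solution near that time.
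\end{proof}

\subsection{Trees.}
Put $L=|\log\eps|$. Let $H$ be a solution on $[0,t]$, and let $\ell$ be a line which is apart from $H$ at time $t$. We \emph{explore} $\ell$ in $H$ as follows.

Follow $\ell$ backward, without disturbing $H$. If it stays apart from $H$ down to time zero, it is a \emph{leaf}. Otherwise it \emph{branches} at the last time $s$ at which it is at distance $\eps$ from a molecule $j$. Let $H'$ be the backward solution from $H(s)\setminus j$. The three \emph{children} of $\ell$ are:
\begin{itemize}
\item the line $\ell_*$ of $j$ at time $s$;
\item the incoming lines $\ell',\ell_*'$ of the two-body encounter whose outgoing lines are $\ell,\ell_*$.
\end{itemize}
Each child is explored in $H'$, starting from time $s$. To the branching, at position $x$, we attach the \emph{box} $[s-\eps L,s]\times\bar B(x,\eps L^2)$. The \emph{skeleton} of the resulting tree is the union of the explored segments and the boxes.

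Fix an integer $n$. The exploration is \emph{valid} on an interval $I$ with upper endpoint $t$ if, within $I$:
\begin{enumerate}
\item there are at most $n$ branchings, each with $\tau\le n$, and all lines have $E\le n$;
\item each box is apart from the corresponding $H'$;
\item before each box, the skeletons of $\ell'$ and $\ell_*'$ are apart.
\end{enumerate}
The line $\ell$ is \emph{$n$-good}, or just good, if the exploration is valid on $[0,t]$, no box meets time zero, and $f_0\geq1/n$ at the end of each leaf.

For a good line, define $\Lambda(\ell)=f_0(\ell(0))$ if it is a leaf, and
\[
\Lambda(\ell)=\Lambda(\ell')\Lambda(\ell_*')/\Lambda(\ell_*)
\]
otherwise. Then $C_n^{-1}\le\Lambda\le C_n$. A molecule $j$ of $H$ is explored, and called good, by exploring its line in the backward solution from $H(t)\setminus j$.

Let $H^\ell$ denote the backward solution from $H(t)\cup\ell(t)$.

\begin{lemma}\label{lem:loc}
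Let $\eps$ be small. Suppose the exploration of $\ell$ in $H$ is valid on $I$, with skeleton $K$.
\begin{itemize}
\item[(a)] On $I$, $H^\ell$ is a $K$-modification of $H$.
\item[(b)] Let $\tilde H$ be a $D$-modification of $H$ on $I$, with $D$ apart from $K$. Then the exploration of $\ell$ in $\tilde H$ is valid and identical on $I$. The same holds for the exploration of a molecule.
\item[(c)] If $\ell$ is good, then $W_0(H^\ell(0))=\Lambda(\ell)\,W_0(H(0))$.
\end{itemize}
\end{lemma}

\begin{proof}
We use induction on the number of branchings. The case of none follows from (H1). Let $\ell$ branch at time $s$. By the induction hypothesis, up to time $s$, $H=(H')^{\ell_*}$ is a modification of $H'$ inside the skeleton of $\ell_*$.

(a) After time $s$ we have $H^\ell=H\cup\ell$. During the box, $H=H'\cup\ell_*$, and $H^\ell$ is the union of $H'$ and the two-body solution. The latter stays in the box, because (H2) bounds its speeds. Before the box, Lemma \ref{lem:sup} gives
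\[
H^\ell=(H')^{\ell'}+(H')^{\ell_*'}-H' .
\]
Composing these modifications gives (a).

(b) The molecules in which $H$ and $\tilde H$ differ are apart from $K$. So $\ell$ meets the same molecule $j$ at the same time in both. By Lemma \ref{lem:sup}, $\tilde H'$ is a $D$-modification of $H'$. The box is therefore apart from $\tilde H'$, and the induction hypothesis applies to the children. For a molecule, (a) and Lemma \ref{lem:sup} show that removing it from $H$ and from $\tilde H$ gives $D$-modifications of each other. We then apply the statement for lines.

(c) By the formulas in (a), $H^\ell(0)$ is obtained from $H(0)$ in steps. Each step adds or removes the endpoint of one leaf, which is apart from all other molecules present. The exclusion factor in $W_0$ is unchanged, and the product of the values of $f_0$ is multiplied by $\Lambda(\ell)$.
\end{proof}

\subsection{The insertion identity.}
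Let $Y(t)$ be the random gas. Let $g^n_t(\ell)$ be the indicator that $\ell$ is $n$-good in the gas at time $t$, and put $\lambda^n_t=g^n_t\Lambda$. Both increase with $n$, and we often omit the indices. Liouville's theorem and Lemma \ref{lem:loc}(c) give, for $\Psi\ge0$,
\begin{equation}\label{eq:gnz}
\E\,\frac1\mu\sum_{j\text{ good}}\Psi\big(Y(t)\setminus j,\,z_j(t)\big)=\E\int\lambda_t(\ell)\,\Psi\big(Y(t),\ell(t)\big)\,d\ell .
\end{equation}

The initial correlation functions are at most $f_0^{\otimes k}$. By (H2), all moments of $\mu^{-1}\sum_j(1+|v_j(t)|^2)$ are therefore bounded. Put
\[
\psi=1+C_0+E,\qquad \Delta^n(t)=\int\psi f_0\,dz-\E\int\psi\,\lambda^n_t\,d\ell .
\]
Good molecules are apart from all others. So (H2) and \eqref{eq:gnz} give
\begin{equation}\label{eq:bad}
\E\,\frac1\mu\sum_{j\text{ not $n$-good}}\big(1+\tfrac12|v_j(t)|^2\big)\le\Delta^n(t).
\end{equation}

We shall often use the area formula for the map
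\begin{equation}\label{eq:area}
(s,\omega)\mapsto x_j(s)+\eps\omega-sv,\qquad\text{with Jacobian }\ \mu^{-1}|(v-v_j(s))\cdot\omega| .
\end{equation}
Consider, for instance, a line of bounded speed which is independent of the gas and has a bounded density in position. The probability that it comes within $r\eps$ of a molecule, during a given interval of length $\sigma$, is at most a constant times
\begin{equation}\label{eq:hit}
r^d\eps+r^{d-1}\sigma .
\end{equation}

\section{Tools for the analysis of trees}\label{sec:tools}

In this section we show that removing one good molecule does not change the trees of other lines. The integer $n$ is fixed, and no information about Boltzmann's equation is used.

\subsection{Probes.}
A \emph{probe} is a family of measures $m$, indexed by $\eps$ and independent of the gas, on tuples $(t,\ell_1,\dots,\ell_k)$ with $t\in[0,T]$. The tuples may carry further labels. On each set where the energies of the lines are bounded, we require:
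\begin{itemize}
\item[(P1)] the marginal of each $\ell_a$ is at most a constant times $d\ell$;
\item[(P2)] for $a\ne b$, $\displaystyle\lim_{\delta\to0}\limsup_{\eps\to0}m\{|x_a(0)-x_b(0)|+|v_a-v_b|<\delta\}=0$.
\end{itemize}
The joint law of the lines may be singular. An event is \emph{negligible} if its measure under $\mathbb P\otimes m$, at bounded energies, tends to zero.

Given $t_0\geq0$ and an index $a$, define
\[
dm_a^\pm=dm\ \mathbf 1_{t_0<s<t}\,ds\ B_\pm\,d\omega\,d\xi_*,
\]
where $\ell_a(s)=(x,\xi)$ and $\ell_*(s)=(x-\eps\omega,\xi_*)$. The time of the new tuple is $s$. In $m_a^-$ the line $\ell_*$ is adjoined. In $m_a^+$ the line $\ell_a$ is replaced by $\ell',\ell_*'$, and $\ell_*$ is adjoined when we need it.

These are again probes. Indeed, the collision variables are dominated by a multiple of $ds\,dx\,B_\pm d\omega\, d\xi\, d\xi_*$. So (P1) follows from the invariance of the flux, and the new lines have distinct velocities almost everywhere by (H4). Next, (P2) for $m$ implies
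\begin{equation}\label{eq:far}
\lim_{\delta\to0}\limsup_{\eps\to0}\ m_a^\pm\{|x_a(s)-x_b(s)|<\delta\}=0\qquad(b\neq a)
\end{equation}
at bounded energies. The new lines pass close to $x_a(s)$ at time $s$, so (P2) follows.

The line $\ell_a$ makes an \emph{entry} or an \emph{exit} when it crosses the sphere of radius $\eps$ about a molecule $j$. Apply \eqref{eq:area} in the variable $\ell_a$, and then \eqref{eq:gnz} at time $s$. This gives
\begin{equation}\label{eq:cross}
\E\int dm\sum_{\substack{(s,j):\ t_0<s<t\\ j\text{ good at time }s}}\Psi\big(s,Y(s)\setminus j,z_j(s)\big)
=\E\int\lambda_s(\ell_*)\,\Psi\big(s,Y(s),\ell_*(s)\big)\,dm_a^\pm ,
\end{equation}
with exits for the sign $+$ and entries for the sign $-$. The function $\Psi\geq0$ may also depend on the tuple.

\subsection{Removal of a good molecule.}

\begin{proposition}\label{prop:rem}
Consider $m_a^\pm$, and let $b\neq a$. For $m_a^-$ we also allow $b=a$, with trees taken just before time $s$. Outside a negligible event, the following holds whenever $\ell_*$ is good in $Y(s)$:

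The line $\ell_b$ is good in $Y(s)$ if and only if it is good in $Y(s)\cup\ell_*(s)$. In that case the two trees agree, and their skeleton is apart from that of $\ell_*$.
\end{proposition}

\begin{proof}
Let $(R_D)$ be this statement for lines $\ell_*$ with at most $D$ branchings. We prove it by induction on $D$, together with two other statements.

Define a measure on trees with root $\ell$ at time $t$ by
\[
\Pi_t(\ell)=\delta_{\rm leaf}+C_n\int_0^tds\int B_+\,d\omega\,d\xi_*\ \Pi_s(\ell_*)\otimes\Pi_s(\ell')\otimes\Pi_s(\ell_*'),
\]
restricted to trees satisfying condition (1) of validity. Here $C_n$ bounds $\Lambda$. The total mass is bounded in terms of $n$.

\smallskip
$(U_D)$ Let $m$ be a probe with bounded energies. Let $\Psi\in[0,1]$ be a function of $\eps$, the labels and $k$ trees, which vanishes unless each tree has at most $D$ branchings. Then, with $\Psi$ evaluated on the left at the trees of the $\ell_a$ in the gas,
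\[
\E\int\Psi\prod_a g_t(\ell_a)\,dm\le\iint\Psi\prod_a d\Pi_t(\ell_a)\,dm+o(1).
\]

$(A_D)$ Fix $\sigma>0$. For a straight trajectory $\gamma$ of speed at most $\sqrt{2n}$, let $X_\gamma(s,x)$ be the measure of the set of $(\omega,\xi_*)$ such that the line with $\ell_*(s)=(x-\eps\omega,\xi_*)$ is good, has at most $D$ branchings, and has a skeleton which comes within $\delta$ of $\gamma$ at some time $\le s-\sigma$. Then
\[
\lim_{\delta\to0}\limsup_{\eps\to0}\ \sup_s\ \E\int\sup_\gamma X_\gamma(s,x)\,dx=0 .
\]

Statement $(U_0)$ is trivial. We show $(U_D)\Rightarrow(A_D)\Rightarrow(R_D)\Rightarrow(U_{D+1})$.

\smallskip
\emph{Step 1: $(U_D)\Rightarrow(A_D)$.} Boost a whole tree by $u$, so that its positions at time $r$ move by $(r-s)u$. By (H3) this preserves the measure $d\omega\,d\xi_*\,d\Pi_s(\ell_*)$, apart from the energy cutoff.

For a fixed tree, consider those $|u|\le1$ for which the boosted skeleton comes within $2\delta$ of $\gamma$ before time $s-\sigma$. They lie in a $C_\sigma\delta$-neighbourhood of boundedly many curves of bounded length. Averaging over $u$, with a larger cutoff, shows that this event has measure at most $C_{n,\sigma}\delta^{d-1}$ under $d\omega\,d\xi_*\,d\Pi_s$, uniformly in $s,x,\gamma$.

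Take $x$ uniform and $p$ independent copies of $(\omega,\xi_*)$. This is a probe, for any choice of $s=s_\eps$. By $(U_D)$, with $2\delta$ in place of $\delta$,
\[
\E\int X_\gamma^p\,dx\le(C_{n,\sigma}\delta^{d-1})^p+o(1).
\]
Sum over a $\delta$-net of $C_n\delta^{-2d}$ trajectories $\gamma$, and take $p=2d+1$.

\smallskip
\emph{Step 2: $(A_D)\Rightarrow(R_D)$.} Let $K_*$ be the skeleton of $\ell_*$. By Lemma \ref{lem:loc}(a), the two gases are $K_*$-modifications of each other. Explore $\ell_b$ in $Y(s)$ on the largest interval of validity, and let $\Gamma$ be the closure of the segments found. It consists of at most $3n+1$ segments, and \emph{it does not depend on $(\omega,\xi_*)$}.

Suppose $\ell_b$ is good in one of the two gases, with skeleton $K$. If $K$ is apart from $K_*$, Lemma \ref{lem:loc}(b) gives the conclusion. Otherwise let $s_0$ be the last time at which they are not apart. By Lemma \ref{lem:loc}(b), the two explorations agree after $s_0$. Hence $K_*$ is within $3\eps L^2$ of $\Gamma$ at time $s_0$.

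For fixed $\sigma$, the case $s_0\le s-\sigma$ is negligible by $(A_D)$ and (P1). It remains to show that the case $s_0>s-\sigma$ has small measure when $\sigma$ is small. For $b\ne a$ it forces $|x_a(s)-x_b(s)|\le C_n\sigma+o(1)$, and \eqref{eq:far} applies. For $b=a$, by \eqref{eq:hit} we may assume that neither $\ell_a$ nor $\ell_*$ meets the gas during $[s-\sigma,s]$. They are then straight lines which separate backward in time, so this case does not occur.

\smallskip
\emph{Step 3: $(R_D)\Rightarrow(U_{D+1})$.} We use induction on the total number of branchings allowed by $\Psi$. Forests with no branching are accounted for by $\delta_{\rm leaf}$.

In any other forest, consider the latest branching. It is an exit of some $\ell_a$ from a good molecule $j$ with at most $D$ branchings. Sum over $a$ and over all such exits, and apply \eqref{eq:cross} with $t_0=0$. The three children are explored in the gas without $j$. By $(R_D)$, the other lines may be explored in that gas too. Bound $\lambda(\ell_*)$ by $C_n$, and apply the induction hypothesis to $m_a^+$. The result is the decomposition of $\prod_a\Pi_t(\ell_a)$ according to the latest branching.
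\end{proof}

\subsection{Two consequences.}

\begin{lemma}\label{lem:clean}
Under $m_a^+$ the following events are negligible:
\begin{itemize}
\item $\tau>L$, or the box meets time zero;
\item the box is not apart from the gas;
\item $\ell',\ell_*'$ are good, but their skeletons are not apart before the box.
\end{itemize}
Outside these events, the values of $g$ and $\lambda$ on the three children are the same at the exit time $s$ and at the entry time $s-\eps\tau$.
\end{lemma}

\begin{proof}
The first two items follow from (H3) and \eqref{eq:hit}, and they imply the last sentence. For the third, change to the entry variables. The measure is then dominated by a multiple of $\tilde m_1^-$, where $\tilde m$ is the probe $d\ell$ at time $T$ and $t_0=0$. Apply Proposition \ref{prop:rem} with $b=a$.
\end{proof}

\begin{lemma}\label{lem:many}
Let $\Psi$ be a bounded function of $k$ good trees. Uniformly in $t$ and in $\|\Psi\|_\infty\le1$,
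\[
\E\,\mu^{-k}\sum_{\substack{j_1,\dots,j_k\\ \text{distinct, good}}}\Psi=\E\int\Psi\prod_a\lambda_t(\ell_a)\,d\ell_1\cdots d\ell_k+o(1).
\]
\end{lemma}

\begin{proof}
Convert the sums into integrals one at a time by \eqref{eq:gnz}. Each time, we must check that removing the molecule does not change the trees of the remaining molecules and lines. Step 2 above applies, since Lemma \ref{lem:loc}(b) covers molecules. The removed line has bounded density given the rest. So $(A_n)$ applies, and its position is within $\delta$ of another chosen position only with measure $O(\delta^d)$. The factors $N/\mu$ have bounded moments.
\end{proof}

\section{The gain-only barrier}\label{sec:gain}

In this section we set up an induction in time and obtain upper bounds from the gain term.

Fix a sequence $\eps\to0$ and a free ultrafilter on it, and let $\lim_\eps$ be the limit along the ultrafilter. It suffices to prove Theorem \ref{thm:main} for every such limit. For a probe $m$ and a function $F\geq0$, put
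\begin{align*}
\M(m)&=\lim_{n\to\infty}\lim_\eps\ \E\int\prod_a\lambda^n_t(\ell_a)\,dm,\\
[m,F]&=\lim_{n\to\infty}\lim_\eps\int_{\max E\le n}\prod_aF(t,\ell_a(t))\,dm .
\end{align*}
The limits in $n$ are monotone. For $m_a^+$, the products do not include $\ell_*$.

The induction hypothesis at time $t_0$ has two parts:
\begin{gather}
\M(m)=[m,f]\quad\text{for every probe with times in }[0,t_0],\label{eq:I1}\\
\lim_{n\to\infty}\lim_\eps\ \E\int_{E\le R}\big(1-g^n_{t_0}\big)\,d\ell=0\quad\text{for every }R.\label{eq:I2}
\end{gather}
It holds for $t_0=0$, by \eqref{eq:hit} and $f_0>0$. We assume it at $t_0$ and prove it at $t_1=t_0+h\le T$. The smallness required of $h$ will not depend on $t_0$. We write $m^0$ for the probe $m$ with its time replaced by $t_0$.

\subsection{Upper bounds.}
Put
\[
G=2Ae^{-\beta E/2},\qquad \bar f=A\exp\big(-\beta E+\kappa_0(t-t_0)(1+E)\big).
\]
Choose $\kappa_0$ so that $4\int B_\pm G(\xi_*)\,d\omega\, d\xi_*\le\kappa_0(1+E)$. Then take $h$ so small that $\bar f\le G$ on $[t_0,t_1]$.

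Conservation of energy gives $\bar f(\xi')\bar f(\xi_*')=\bar f(\xi)\bar f(\xi_*)$, so $\bar f$ is a supersolution of the gain-only equation. By the product rule, for either sign and every probe with times in $[t_0,t_1]$,
\begin{equation}\label{eq:bar}
[m^0,\bar f]+4\sum_a[m_a^\pm,\bar f]\le[m,\bar f].
\end{equation}

\begin{proposition}\label{prop:up}
If $m$ has times in $[t_0,t_1]$, then $\M(m)\le[m,\bar f]$. Consequently $\M(m)\le[m,G]$ for every probe with times in $[0,t_1]$.
\end{proposition}

\begin{proof}
Fix $n$. Let $\M_J(m)$ be the limit in $\eps$ of the contribution of forests with at most $J$ branchings, with $\M_{-1}=0$. If there is no branching after $t_0$, the product of the $\lambda^n$ equals its value at $t_0$.

Otherwise consider the latest branching, an exit of some $\ell_a$. There
\begin{equation}\label{eq:birth}
\lambda^n_{s+}(\ell_a)\le\frac{g^n(\ell_*)}{\Lambda(\ell_*)}\,\lambda^n(\ell')\,\lambda^n(\ell_*').
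\end{equation}
Apply \eqref{eq:cross}, which cancels the denominator, and then Proposition \ref{prop:rem}. With \eqref{eq:I1} we obtain
\[
\M_J(m)\le[m^0,f]+\sum_a\M_{J-1}(m_a^+).
\]
Induction on $J$ and \eqref{eq:bar} give the claim.
\end{proof}

\subsection{Averaging over the collision parameters.}
The function $\lambda$ has no pointwise bound uniform in $n$. The next lemma provides one after a very small amount of averaging. It is the main use of (H4). Write
\[
d\mathfrak c=ds\,dx\,B_+\,d\omega\,d\xi\,d\xi_*,\qquad 0<s<t_1 .
\]

\begin{lemma}\label{lem:av}
Fix $n$.
\begin{itemize}
\item[(a)] Let $I\in[0,1]$ be any function of $\eps$, the gas and $(s,\ell_*,v)$. Then
\[
\E\int I\,\psi(\xi)\,\lambda_s(\ell')\lambda_s(\ell_*')\,d\mathfrak c\le\E\int I\,\psi(\xi)\,G(\xi)G(\xi_*)\,d\mathfrak c+o(1).
\]
\item[(b)] Let $w_s(\xi)$ be continuous in $s$, with $0\le w_s\le e^{-\beta E/8}$. Then, over $t_0<s<t_1$,
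\[
\E\int w_s(\xi)\,\lambda_s(\ell_*)\big(1-g_s(\ell')\big)d\mathfrak c\le\E\int w_s(\xi)\,G(\xi_*)\big(1-g_s(\ell')\big)d\mathfrak c+o(1).
\]
The same holds with $\ell_*'$ in place of $\ell'$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Disintegrate the finite measure $\psi(\xi)G(\xi)G(\xi_*)\,d\mathfrak c$ as $\pi(d\theta)\,\nu_\theta(d\omega\, d\zeta)$, where $\theta=(s,\ell_*,v)$ and $\nu_\theta$ is a probability. Put
\[
X(\theta)=\int\frac{\lambda_s(\ell')\lambda_s(\ell_*')}{G(\xi')G(\xi_*')}\,d\nu_\theta .
\]
The left side of (a) is $\E\int IX\,d\pi$.

Take $p$ independent samples from $\nu_\theta$. By (H4), the resulting $2p$ lines have distinct velocities almost surely. They form a probe, also after multiplication by the weights $1/G$. Proposition \ref{prop:up} gives
\[
\lim_\eps\E\int X^p\,d\pi\le\int d\pi\qquad\text{for every }p .
\]
Since $(X-1)_+\le\delta+(1+\delta)^{1-p}X^p$, it follows that $\E\int(X-1)_+d\pi\to0$.

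(b) By Lemma \ref{lem:clean} we may evaluate everything at the entry time. Let $\theta$ consist of the entry time and $\ell'$, and average $\lambda(\ell_*)/G(\xi_*)$ over $(\omega',\xi_*')$. By (H4) for the inverse map, independent samples of $\ell_*$ have distinct velocities. Conclude as in (a). The case of $\ell_*'$ is the same.
\end{proof}

\section{Propagation of goodness}\label{sec:good}

In this section we show that almost all molecules, and almost all lines, remain good on $[t_0,t_1]$. Put
\[
\bar\Delta=\lim_{n\to\infty}\lim_\eps\int_{t_0}^{t_1}\Delta^n(t)\,dt .
\]

\subsection{The balance law.}
Along a line, $\lambda^n_t$ is piecewise constant. A non-zero value is created at time zero or at an exit, and it is ended by the next entry.

Let $\M^g(m_a^+)$ be defined like $\M(m_a^+)$, with the extra factor $g^n(\ell_*)$. Let $\mathsf B^{n,n'}(m)$ be the expected total decrease of $\prod_a\lambda^n(\ell_a)$ during $(t_0,t)$, integrated against $m$, at entries into molecules that are not $n'$-good. If several lines jump at once, we let them jump in turn. Put
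\[
\mathsf B(m)=\lim_{n\to\infty}\lim_{n'\to\infty}\lim_\eps\mathsf B^{n,n'}(m).
\]

\begin{proposition}\label{prop:bal}
If $m$ has times in $[t_0,t_1]$ and $[m,\bar f]<\infty$, then
\begin{equation}\label{eq:bal}
\M(m)=[m^0,f]+\sum_a\big(\M^g(m_a^+)-\M(m_a^-)\big)-\mathsf B(m).
\end{equation}
\end{proposition}

\begin{proof}
Write $\prod_a\lambda^n_t(\ell_a)$ as its value at $t_0$, plus its jumps at exits, minus its jumps at entries. Apply \eqref{eq:cross} and Proposition \ref{prop:rem} to the exits, and to the entries into $n'$-good molecules. The latter give
\[
\sum_a\E\int\lambda^{n'}(\ell_*)\prod_b\lambda^n(\ell_b)\,dm_a^-+o(1).
\]

The exits are bounded above by \eqref{eq:birth}. Conversely, suppose the three children are $n_0$-good, with $3n_0<n$ and $\tau\le n$. Outside the events of Lemma \ref{lem:clean}, $\ell_a$ is then $n$-good and \eqref{eq:birth} is an equality. For fixed $n_0$, the part with $\tau>n$ vanishes as $n\to\infty$. So the exits of $\ell_a$ contribute $\M^g(m_a^+)$ in the limit.

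These limits are monotone. They are finite by Proposition \ref{prop:up} and \eqref{eq:bar}.
\end{proof}

\subsection{Molecules that are not good cannot aim.}
The constant in the next estimate is independent of $n$. This is the central point of the paper.

\begin{proposition}\label{prop:aim}
For the probe $dm=\psi\,d\ell\,dt$ on $[t_0,t_1]$, we have $\mathsf B(m)\le Ch\bar\Delta$.
\end{proposition}

\begin{proof}
Fix $n\le n'$. The integral in $t$ gives the factor $h$. We must estimate, with the weight $\psi$, the values of $\lambda^n$ which are ended during $(t_0,t_1)$ by a molecule that is not $n'$-good.

Values created at time zero are at most $G$. By \eqref{eq:area} and \eqref{eq:bad}, they contribute at most $C\int_{t_0}^{t_1}\Delta^{n'}$. It remains to treat the values created at an exit $s\in(0,t_1)$ from an $n$-good molecule $j$.

\smallskip
\emph{Step 1: short flights.} We discard the values ended before time $s+\sigma$. After \eqref{eq:cross} and the bound $\lambda\le C_n$, the lines $\ell,\ell_*$ have bounded densities and are independent of the gas without $j$. For small $\sigma$ they do not meet each other again before $s+\sigma$. So if $\ell$ meets the full gas in that period, then $\ell$ or $\ell_*$ meets the forward evolution of the gas without $j$. By \eqref{eq:hit}, the cost is $C_n\sigma+o(1)$.

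\smallskip
\emph{Step 2: suspect molecules.} Cut $[t_0,t_1]$ into intervals of length $\rho$. Call a molecule \emph{suspect} throughout one of them if it fails to be $n'$-good at some time in it. Put
\[
S=\frac1\mu\int_{t_0}^{t_1}\sum_{i\text{ suspect at }r}\big(1+|v_i(r)|\big)\,dr .
\]
Goodness does not change during a free flight. So a suspect molecule which is $n'$-good at time $r$ has a contact during $[r-\rho,r+\rho]$. By \eqref{eq:gnz}, \eqref{eq:hit} and \eqref{eq:bad},
\begin{equation}\label{eq:S}
\E S\le C\int_{t_0}^{t_1}\Delta^{n'}dt+C_{n'}\rho+o(1).
\end{equation}

\smallskip
\emph{Step 3: averaging.} Let $I(s,y,v)$ be the indicator that $y+(r-s)v$ comes within $2\eps$ of a suspect molecule at some time $r\ge s+\sigma$. The line $\ell$ starts within $\eps$ of $x_j(s)$. So $I(s,x_j(s),v)=1$ for all the values that remain.

This indicator depends on the whole gas, but not on $(\omega,\zeta)$. Apply \eqref{eq:birth}, \eqref{eq:cross} and Lemma \ref{lem:av}(a), and then \eqref{eq:gnz} in reverse. Up to $o(1)$, the remaining contribution is at most
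\begin{equation}\label{eq:rest}
C\,\E\int_0^{t_1}\frac1\mu\sum_{j\ n\text{-good}}\frac{G(\xi_j)^{1/2}}{\Lambda_j}\int I\big(s,x_j(s),v\big)\,e^{-\beta|v|^2/8}\,dv\,ds .
\end{equation}

\smallskip
\emph{Step 4: geometry.} Let $K_u$ be the density of the image of $(1+|v|)e^{-\beta|v|^2/8}dv$ under $v\mapsto uv\in\mathbb T^d$. Its integral does not depend on $u$, and it is uniformly continuous for $\sigma\le u\le T$. The map
\[
(r,\omega)\mapsto v=\frac{x_i(r)+2\eps\omega-y}{r-s}
\]
has Jacobian $(2\eps)^{d-1}(r-s)^{-d}|(v_i-v)\cdot\omega|$, for each lift of $x_i$ to $\mathbb R^d$. Rays which are already within $2\eps$ of a molecule at time $s+\sigma$, or at the start of an interval, contribute $C_{\sigma,\rho}N\eps^d$. Hence
\[
\int I(s,y,v)\,e^{-\beta|v|^2/8}dv\le\frac C\mu\int_{r\ge s+\sigma}\sum_{i\text{ suspect}}(1+|v_i|)\,K_{r-s}\big(x_i(r)-y\big)\,dr ,
\]
up to an error which tends to zero in $L^2(\mathbb P)$, uniformly in $s,y$. So \eqref{eq:rest} is at most $C\,\E[S\sup_{r,p}Z(r,p)]+o(1)$, where
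\[
Z(r,p)=\int_0^{r-\sigma}\frac1\mu\sum_{j\ n\text{-good}}\frac{G(\xi_j)^{1/2}}{\Lambda_j}\,K_{r-s}\big(p-x_j(s)\big)\,ds .
\]

Put $c=\int G^{1/2}d\xi\int K_u\,dx$. By Lemma \ref{lem:many} and $\lambda/\Lambda\le1$, the $k$-th moment of the integrand of $Z$ is at most $c^k+o(1)$ for every $k$, uniformly in $s$. Its excess over $c$ therefore tends to zero in $L^2(\mathbb P)$. A finite net in $(r,p)$ and the uniform continuity of $K$ give $(\sup Z-cT)_+\to0$ in $L^2(\mathbb P)$.

Since $S$ is bounded in $L^2(\mathbb P)$, \eqref{eq:rest} is at most $C\,\E S+o(1)$. Use \eqref{eq:S}, and let $\eps\to0$, then $\rho,\sigma\to0$, then $n'\to\infty$.
\end{proof}

\subsection{Closing the estimates.}
Let $\kappa$ be a large constant, and take $h$ with $\kappa h\le\beta/8$. Put
\[
w_t=\exp\big(-\tfrac\beta8E-\kappa(t-t_0)(1+E)\big),\qquad
q=\lim_{n\to\infty}\lim_\eps\ \E\int_{t_0}^{t_1}\!\!\int(1+E)\,w_t\,(1-g_t^n)\,d\ell\,dt .
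\]
Both $q$ and $\bar\Delta$ are finite. The constants below do not depend on $\kappa$ or $h$.

\begin{proposition}\label{prop:zero}
If $\kappa$ is large and $h$ is small, then $q=\bar\Delta=0$, and \eqref{eq:I2} holds at $t_1$.
\end{proposition}

\begin{proof}
\emph{Molecules.} Apply \eqref{eq:bal} to the probe of Proposition \ref{prop:aim}. The solution $f$ conserves mass and energy, so
\[
\bar\Delta=\M(m_1^-)-\M^g(m_1^+)+\mathsf B(m).
\]
The measures $m_1^\pm$ carry the weight $(t_1-s)\psi(\xi)$. In $\M(m_1^\pm)$ we may replace $\psi(\xi)$ by $\frac12(\psi(\xi)+\psi(\xi_*))$, by the symmetry between the two molecules. This sum is conserved. The invariance of the flux and Lemma \ref{lem:clean} then give $\M(m_1^-)=\M(m_1^+)$.

Apply Lemma \ref{lem:av}(a) with $I=\mathbf 1_{s>t_0}(1-g_s(\ell_*))$. Since $(1+|v_*|)G(\xi_*)\le Cw_s(\xi_*)$, we get $\M(m_1^+)-\M^g(m_1^+)\le Chq$. Therefore
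\begin{equation}\label{eq:D}
\bar\Delta\le Ch\,(q+\bar\Delta).
\end{equation}

\emph{Lines.} Let $n'>3n$. If $\ell$ is not $n'$-good at time $t$, then one of the following occurs:
\begin{enumerate}
\item $\ell$ is within $\eps$ of a molecule at time $t$, or it was not $n'$-good at $t_0$;
\item during $(t_0,t)$ it exits from a molecule that is not $n$-good;
\item during $(t_0,t)$ it exits from an $n$-good molecule, and $\ell'$ or $\ell_*'$ is not $n$-good;
\item during $(t_0,t)$ it exits from an $n$-good molecule, and $\tau>n'$ or one of the events of Lemma \ref{lem:clean} occurs.
\end{enumerate}
Multiply by $(1+E)w_t$ and integrate. An exit at time $s$ receives the weight
\[
\int_s^{t_1}(1+E)w_t\,dt\le\kappa^{-1}w_s .
\]
Cases (1) and (4) vanish as $\eps\to0$ and then $n'\to\infty$, by \eqref{eq:hit}, \eqref{eq:I2} and Lemma \ref{lem:clean}. Case (2) contributes at most $C\kappa^{-1}\int_{t_0}^{t_1}\Delta^n$, by \eqref{eq:area} and \eqref{eq:bad}.

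In case (3), apply \eqref{eq:cross} and Lemma \ref{lem:av}(b). We have
\[
w_s(\xi)G(\xi_*)\le Cw_s(\xi)w_s(\xi_*)=Cw_s(\xi')w_s(\xi_*').
\]
Changing to the entry variables, by Lemma \ref{lem:clean}, bounds this case by
\[
C\kappa^{-1}\,\E\int_{t_0}^{t_1}\!\!\int(1+|v|)\,w_s\,(1-g^n_s)\,d\ell\,ds+o(1).
\]
Letting $n\to\infty$, we obtain
\begin{equation}\label{eq:q}
q\le C\kappa^{-1}(q+\bar\Delta).
\end{equation}

Choose $\kappa\geq4C$, and then $h$ with $Ch\le\frac14$. Adding \eqref{eq:D} and \eqref{eq:q} gives $q=\bar\Delta=0$. The same four cases at the fixed time $t_1$, with the weight $w_{t_1}\le w_s$, now give \eqref{eq:I2} at $t_1$.
\end{proof}

\section{The full equation}

In this section we restore the loss term and identify the limit.

\subsection{Uniqueness for the hierarchy.}
Let $m$ have times in $[t_0,t_1]$, with $[m,\bar f]<\infty$. By (P1), \eqref{eq:area} and \eqref{eq:bad},
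\[
\mathsf B^{n,n'}(m)\le C_{n,m}\int_{t_0}^{t_1}\Delta^{n'}dt .
\]
So $\bar\Delta=0$ gives $\mathsf B(m)=0$. Under $m_a^+$ the pair $(s,\ell_*)$ has bounded density at bounded energies, so $q=0$ gives $\M^g(m_a^+)=\M(m_a^+)$. Thus \eqref{eq:bal} becomes
\begin{equation}\label{eq:hier}
\M(m)=[m^0,f]+\sum_a\big(\M(m_a^+)-\M(m_a^-)\big).
\end{equation}

\begin{lemma}
The functional $m\mapsto[m,f]$ also satisfies \eqref{eq:hier}.
\end{lemma}

\begin{proof}
By monotone convergence and \eqref{eq:bar}, we may assume that $m$ has bounded energies. Then $f$ is Lipschitz in time along the lines. Apply the product rule to $\prod_af(t,\ell_a(t))$.

Let $P(s,z)$ be the integral in \eqref{eq:B} before the average $\langle\cdot\rangle$ is taken. Let $P_\eps$ be the same integral with $f$ evaluated on the lines appearing in $m_a^\pm$. By (P1) and integration by parts in $s$, it suffices to show that
\[
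\sup_t\Big|\int_{t_0}^t\big(P_\eps-\langle P\rangle\big)(s,\ell(s))\,ds\Big|\to0\qquad\text{in }L^1(\{E\le R\},d\ell).
\]
Since $f$ is invariant under $\phi$, $P_\eps$ differs from $P$ only by translations in $x$. For fixed collision data these have size $O(\eps)$. Continuity of translations in $L^1$ and dominated convergence give $P_\eps-P\to0$ in $L^1(ds\,dz)$. Finally, approximate $s\mapsto P(s,x+sv,\xi)$ by step functions with values in $L^1$, and apply the mean ergodic theorem to $\phi_{s/\eps}$ on each step.
\end{proof}

Put $\mathsf D(m)=\M(m)-[m,f]$. Both terms lie between $0$ and $[m,\bar f]$, so $|\mathsf D(m)|\le[m,\bar f]$. Suppose $|\mathsf D(m)|\le\vartheta[m,\bar f]$ for all the probes under consideration. Then \eqref{eq:hier} and \eqref{eq:bar} give
\[
|\mathsf D(m)|\le\vartheta\sum_a\big([m_a^+,\bar f]+[m_a^-,\bar f]\big)\le\frac\vartheta2\,[m,\bar f].
\]
Hence $\mathsf D=0$. Truncating the energies removes the condition $[m,\bar f]<\infty$, so \eqref{eq:I1} holds at $t_1$. Since $h$ does not depend on $t_0$, finitely many steps give \eqref{eq:I1} at time $T$.

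\subsection{Proof of Theorem \ref{thm:main}.}
Choose any times $t_\eps\in[0,T]$ and any measurable functions $\varphi_\eps(z_1,\dots,z_k)\in[0,1]$. Apply \eqref{eq:I1} to the probe $\psi\,d\ell$ at time $t_\eps$. This gives
\[
\lim_{n\to\infty}\lim_\eps\Delta^n(t_\eps)=0 .
\]
By \eqref{eq:bad} and the Cauchy--Schwarz inequality, the tuples containing a molecule that is not $n$-good contribute at most $C_k\Delta^n(t_\eps)^{1/2}$ to $\int\varphi_\eps f_k^\eps(t_\eps)$.

To the other tuples apply Lemma \ref{lem:many}. Then apply \eqref{eq:I1} to the probe $\varphi_\eps\,d\ell_1\cdots d\ell_k$ at time $t_\eps$. We find
\[
\lim_\eps\int\varphi_\eps\big(f_k^\eps(t_\eps)-f(t_\eps)^{\otimes k}\big)=0 .
\]
Since $t_\eps$, $\varphi_\eps$ and the ultrafilter were arbitrary, the theorem follows.\qed

\end{document}
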